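\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage[english]{babel}
\usepackage{amsfonts}
\usepackage{amssymb, amsthm}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newcommand{\Alt}{\operatorname{Alt}}

\begin{document}

\title{Prime Power Congruences and Graphs-plus-Cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the cycle-plus-triangles parity theorem of Fleischner, Stiebitz and
Petrov from the modulus 4 to all prime powers. It follows that a graph of maximum
degree $\Delta$ plus disjoint copies of $K_{2\Delta}$ is $2\Delta$-choosable
whenever $2\Delta+1$ is a prime power. This proves the strong colouring conjecture
for these $\Delta$, and in particular solves the cycles-plus-$K_4$'s problem.
For general $\Delta$ the strong chromatic number is at most
$2\Delta+O(\Delta^{0.525})$, which improves Haxell's bound $(11/4+o(1))\Delta$ and
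is asymptotically sharp. We also sharpen Petrov's theorem on Eulerian transversals
and extend it to all finite fields.
\end{abstract}

Our main result concerns the graph polynomial $P_G=\prod_{uv\in E(G)}(x_u-x_v)$,
where the edges are oriented arbitrarily. If $G$ is $2k$-regular, its
\emph{central coefficient} is the coefficient of $\prod x_v^k$ in $P_G$, defined up
to sign. Graphs may have multiple edges but no loops, and in a sum $G+G'$ the
multiplicities of edges are added.

\begin{theorem}\label{main}
Let $q$ be a power of a prime $p$ and let $r\ge2$. Assume that either $r=q-1$, or
$r<q=p$. Let $K$ be a disjoint union of $n$ complete graphs on $r$ vertices, with
ground set $V$. Let $H$ be a graph on $V$ in which every subgraph $H'$ with at least
one edge has an edge $uv$ satisfying
$$
\deg_{H'}u+\deg_{H'}v\le 2r-q+1.
$$
Then $H$ is contained in an $(r-1)$-regular graph $\Gamma$ on $V$ such that the
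central coefficient of $K+\Gamma$ is not divisible by $q$.
\end{theorem}

\begin{proof}
Write $\Alt f$ for the signed sum of the images of $f$ under the $(r!)^n$
permutations of variables that preserve every clique of $K$. If $f$ has integer
coefficients and degree at most $r-1$ in each variable, then
$$
\Alt f=D(f)\,P_K
$$
for an integer $D(f)$. Up to a sign independent of $f$, this integer is the
coefficient of $\prod x_v^{r-1}$ in $fP_K$. Both facts are seen on monomials: a
monomial contributes zero unless its exponents on every clique are a permutation of
$0,\dots,r-1$, and then it contributes according to the signs of these permutations.
The operator $\partial=\sum_v\partial/\partial x_v$ commutes with $\Alt$ and kills
all graph polynomials. Hence
\begin{equation}\label{inv}
D(\partial f)=0.
\end{equation}
Call an $(r-1)$-regular graph $\Gamma$ on $V$ \emph{good} if $q\nmid D(P_\Gamma)$.
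We need a good graph containing $H$.

\smallskip
(i) \emph{If there is a good graph, then there is one containing $H$.}
We use induction on the number of edges of $H$. Choose an edge $uv$ of $H$ with
$\deg_Hu+\deg_Hv\le 2r-q+1$ and a good graph $\Gamma$ containing $H-uv$. Call the
edges of $\Gamma$ outside $H-uv$ free. If a free edge joins $u$ and $v$, we are done.
Otherwise there are
$$
(r-\deg_Hu)+(r-\deg_Hv)\ge q-1
$$
distinct free edges at $u$ and $v$. Select $\ell=q-1$ of them, say $A$ edges at $u$
and $\ell-A$ edges at $v$. Let $y_1,\dots,y_\ell$ be the variables of their other
ends. These may repeat, but they differ from $x_u$ and $x_v$. Let $R$ be the
polynomial of the graph formed by all unselected edges of $\Gamma$. For
$S\subset\{1,\dots,\ell\}$ with $|S|=A$ put
$$
P_S=R\prod_{i\in S}(x_u-y_i)\prod_{i\notin S}(x_v-y_i).
$$
One of these polynomials is $\pm P_\Gamma$. We claim that
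\begin{equation}\label{key}
\sum_{|S|=A}D(P_S)\equiv0\pmod q.
\end{equation}

Write $\prod_{i}(t-y_i)=\sum_{j=0}^{\ell}\varphi_jt^j$, and let $g_j(x_u,x_v)$ be
the coefficient of $z^A$ in $(zx_u+x_v)^j(1+z)^{\ell-j}$. It has degree at most $A$
in $x_u$ and at most $\ell-A$ in $x_v$, so $D$ is defined on all products
$R\varphi_ig_j$. The sum $\sum_SP_S$ is the coefficient of $z^A$ in
$R\prod_i\bigl(zx_u+x_v-(1+z)y_i\bigr)$. Therefore
$$
\sum_{|S|=A}P_S=\sum_{j=0}^{\ell}R\varphi_jg_j.
$$
For $0\le j<\ell$ we have $\partial\varphi_j=-(j+1)\varphi_{j+1}$ and
$\partial g_{j+1}=(j+1)g_j$. Also $\partial R=0$. Thus \eqref{inv} gives
$$
0=D\bigl(\partial(R\varphi_jg_{j+1})\bigr)
=(j+1)\bigl(D(R\varphi_jg_j)-D(R\varphi_{j+1}g_{j+1})\bigr).
$$
So the $\ell+1=q$ integers $D(R\varphi_jg_j)$ are all equal, and \eqref{key} follows.

The number of terms in \eqref{key} is $\binom{q-1}{A}\equiv(-1)^A\pmod p$, and one
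of them is not divisible by $q$. Hence the terms are not all congruent modulo $q$.
Any two $A$-sets are connected by exchanges of single elements. So there are sets
$S$, $S'$ with $S\setminus S'=\{i\}$, $S'\setminus S=\{j\}$ and
$q\nmid D(P_S-P_{S'})$. Since
\begin{equation}\label{switch}
(x_u-y_i)(x_v-y_j)-(x_u-y_j)(x_v-y_i)=(x_u-x_v)(y_i-y_j),
\end{equation}
the variables $y_i$ and $y_j$ are distinct, and $P_S-P_{S'}$ is the polynomial of an
$(r-1)$-regular graph. This graph is good. It contains all unselected edges of
$\Gamma$ and a new edge $uv$, so it contains $H$.

\smallskip
(ii) \emph{Construction of a good graph.}
If $q$ is prime, take $\Gamma=K$. Then $D(P_K)=(r!)^n$ is not divisible by $q$, and
the proof is complete.

From now on $q$ is not prime and $r=q-1$. Put $s=q/p$ and $m=s-1$. Let $m_j=m$ for
even $j$ and $m_j=q-2-m$ for odd $j$. Then $m_{j-1}+m_j=q-2=r-1$. Also $m_r=m$,
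because $r$ is even for odd $p$, and all $m_j$ are equal for $p=2$. Consider
$$
C(y,x_1,\dots,x_r,z)=(y-x_1)^{m_0}(x_1-x_2)^{m_1}\cdots
(x_{r-1}-x_r)^{m_{r-1}}(x_r-z)^{m_r}.
$$
This polynomial is invariant under a simultaneous shift of all variables. It is
homogeneous of degree $\binom r2+m$ and has degree $r-1$ in each $x_j$. So its
alternation in $x_1,\dots,x_r$ is
\begin{equation}\label{chain}
\Alt C=c\,(y-z)^m\prod_{i<j}(x_i-x_j)
\end{equation}
for some integer $c$.

Arrange the cliques of $K$ cyclically and number the vertices of each from 1 to $r$.
Inside each clique join the $j$-th vertex to the $(j+1)$-st by $m_j$ edges. Join the
last vertex of each clique to the first vertex of the next one by $m$ edges. We get
an $(r-1)$-regular graph $\Gamma_0$.

To compute $D(P_{\Gamma_0})$, define a linear functional $\kappa$ on
$\mathbb Q[y,z]$ by $\kappa(y^{m-j}z^j)=(-1)^j/\binom mj$ for $0\le j\le m$, and by
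zero on other monomials. The binomial theorem gives
\begin{equation}\label{glue}
\kappa\bigl((a-z)^m(y-b)^m\bigr)=(a-b)^m,\qquad
\kappa\bigl((y-z)^m\bigr)=m+1=s.
\end{equation}
Take a copy of $C$ on each clique, with end variables $y_i,z_i$ for the $i$-th clique.
Multiply these copies and apply $\kappa$ in each pair of variables $(y_{i+1},z_i)$,
with indices modulo $n$. By \eqref{glue} the result is $\pm P_{\Gamma_0}$. This
operation commutes with $\Alt$. If we alternate first, we get
$\pm c^nP_K\prod_i(y_i-z_i)^m$. Then $n-1$ applications of $\kappa$ turn the last
product into $(y_1-z_n)^m$, and the final application gives $s$. Hence
$$
D(P_{\Gamma_0})=\pm sc^n,
$$
and $\Gamma_0$ is good provided that $p\nmid c$.

\smallskip
(iii) \emph{The number $c$ is not divisible by $p$.}
Let $F=\mathbb F_q$ and let $X$ be the space of polynomials in $F[y]$ of degree less
than $s$. For $0\le j\le q$ let $M_j$ be the space of alternating functions
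$f\colon F^j\to X$, written $f(y;x_1,\dots,x_j)$. (Such a function vanishes when two
of the $x_i$ coincide.) Summation over the last argument defines maps
$d\colon M_j\to M_{j-1}$ with $d^2=0$. The additive group of $F$ acts on all these
spaces by $T_tf=f(y+t;x_1+t,\dots,x_j+t)$. The operators
$$
U_i=\sum_{t\in F}t^{m_i}T_t
$$
commute with $d$. We first show that
\begin{equation}\label{exact}
\ker U_j=\operatorname{im}U_{j-1}\quad\mbox{on }M_j,\qquad 0<j<q.
\end{equation}

Consider the regular representation of the additive group of $F$. It consists of the
functions on $F$, that is, of polynomials of degree less than $q$. Here
$(U_if)(x)=\sum_{z\in F}(z-x)^{m_i}f(z)$. As $m_i$ is $s-1$ or $(p-1)s-1$, Lucas'
theorem shows that no $\binom{m_i}{k}$ with $0\le k\le m_i$ is divisible by $p$. So
$U_if=0$ exactly when $\sum_zz^kf(z)=0$ for all $k\le m_i$, that is, when
$\deg f\le q-2-m_i$. By counting dimensions, the image of $U_i$ is the whole space of
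polynomials of degree at most $m_i$. Thus $\ker U_j=\operatorname{im}U_{j-1}$ in the
regular representation.

It remains to see that $M_j$ is a direct sum of regular representations. It is a
direct sum of copies of $X$ indexed by the $j$-subsets $J\subset F$, and translations
permute these copies. Since $0<j<q$, the stabilizer $E$ of $J$ is a proper subgroup,
so $|E|$ divides $s$. The permutations of $J$ induced by $E$ have sign 1 in $F$,
because they have odd order when $p$ is odd. Hence $E$ acts on the corresponding copy
of $X$ just by shifts of $y$. The polynomial $\omega=\prod_{e\in E}(y-e)$ is
$E$-invariant, and
$$
X=\bigoplus_{0\le k<s/|E|}\omega^k\cdot\{f:\deg f<|E|\}.
$$
Each summand is a regular representation of $E$, as one sees by restricting $f$ to
$E$. A representation induced from a regular one is regular, so \eqref{exact} is
proved.

Let $\delta$ be the indicator function of $0\in F$, and put
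$Q_j=(y-x_1)^{m_0}\cdots(x_{j-1}-x_j)^{m_{j-1}}$. Alternating in $x_1,\dots,x_j$,
define elements of $M_j$ by
$$
a_j=\Alt\bigl(Q_j\,x_j^{m_j}\bigr),\qquad b_j=\Alt\bigl(Q_j\,\delta(x_j)\bigr)
\qquad(1\le j\le r),
$$
and set $a_0=y^m$. We have
\begin{equation}\label{zigzag}
U_jb_j=\pm a_j,\qquad db_j=a_{j-1}.
\end{equation}
The first identity holds because $Q_j$ is invariant under shifts and
$\sum_tt^{m_j}\delta(x_j+t)=(-x_j)^{m_j}$. For the second, consider the terms of the
alternation in which the summation variable is not the argument of $\delta$. They
have degree at most $q-2$ in this variable, so they sum to zero over $F$. The other
terms give $a_{j-1}$.

Suppose that $p\mid c$. Then $a_r=0$ by \eqref{chain} with $z=0$. We prove by
downward induction on $j$ that $a_j=U_j(dh)$ for some $h\in M_{j+1}$. For $j=r$ take
$h=0$. If the claim holds for some $j>0$, then \eqref{zigzag} and \eqref{exact} give
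$b_j=\pm dh+U_{j-1}h'$ with $h'\in M_j$. Applying $d$ we get $a_{j-1}=U_{j-1}(dh')$.
In the end, $y^m=U_0f$ for some $f\in M_0=X$. But $t^mf(y+t)$ has degree at most
$2m\le q-2$ in $t$, so $U_0f=0$. This contradiction finishes the proof.
\end{proof}

The case $q=4$ contains the parity theorem of Fleischner and Stiebitz \cite{FS}, from
which Petrov \cite{P} deduced that a cycle-plus-triangles graph has an odd number of
essentially different 3-colourings.

\begin{corollary}
The central coefficient of a cycle of length $3n$ plus $n$ disjoint triangles on its
vertices is congruent to 2 modulo 4.
\end{corollary}

\begin{proof}
Take $q=4$, $r=3$, and let $H$ be the cycle with one edge removed. The only 2-regular
graph on $V$ containing $H$ is the cycle, so the coefficient is not divisible by 4.
It is even, since choosing the opposite variable in each of the $6n$ factors pairs
off equal contributions.
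\end{proof}

We turn to colourings. Recall that a graph is $k$-degenerate if each of its non-empty
subgraphs has a vertex of degree at most $k$. A graph of maximum degree $\Delta$ is
always $\Delta$-degenerate.

\begin{theorem}\label{colour}
Let $H$ be a $k$-degenerate graph of maximum degree at most $\Delta$, where
$1\le k\le\Delta$. Let $G$ be the union of $H$ and vertex-disjoint cliques of size at
most $r$. Then $G$ is $r$-choosable in each of the following cases:

(a) $r=\Delta+k$ and $r+1$ is a prime power;

(b) there is a prime $p$ with $r<p\le 2r+1-\Delta-k$.
\end{theorem}

\begin{proof}
Regard vertices outside the cliques as cliques of size one. By adding isolated
vertices to $H$, enlarge all cliques to size $r$. Every subgraph of $H$ with an edge
has a non-isolated vertex of degree at most $k$, and hence an edge with degree sum at
most $\Delta+k$. So Theorem \ref{main} applies, with $q=r+1$ in case (a) and $q=p$ in
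case (b). It gives a graph $K+\Gamma\supset G$ whose polynomial has degree
$(r-1)|V|$ and a non-zero coefficient of $\prod x_v^{r-1}$. By the Combinatorial
Nullstellensatz \cite{AT,Alon}, such a polynomial does not vanish identically on any
product of $r$-element sets of real numbers. A point where it does not vanish is a
proper colouring from these lists.
\end{proof}

Part (a) is sharp for all $k\le\Delta$: if $H=K_{k,\Delta}$ and its two sides are the
added cliques, then $G=K_{\Delta+k}$. With $k=1$ and $\Delta=2$ it says that paths
plus triangles are 3-choosable. With $k=\Delta=2$ it gives the following.

\begin{corollary}
The union of any family of disjoint cycles and any family of disjoint copies of $K_4$
is 4-choosable.
\end{corollary}

The \emph{strong chromatic number} $s\chi(H)$, introduced by Alon \cite{A} and Fellows
\cite{F}, is the least $r$ with the following property. After isolated vertices are
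added to make the order of $H$ divisible by $r$, the union of $H$ with any spanning
family of disjoint $r$-cliques is $r$-colourable. The strong colouring conjecture (see
\cite{ABZ}) asserts that $s\chi(H)\le2\Delta$ for graphs of maximum degree
$\Delta\ge1$. The graph $K_{\Delta,\Delta}$ shows that this would be best possible.

\begin{corollary}
Let $H$ have maximum degree $\Delta\ge1$. If $2\Delta+1$ is a prime power, then
$s\chi(H)\le2\Delta$. In general, if $p$ is the least prime greater than $2\Delta$,
then
$$
s\chi(H)\le\Delta+\frac{p-1}2=2\Delta+O(\Delta^{0.525}).
$$
The same bounds hold for colourings from lists.
\end{corollary}

\begin{proof}
Put $k=\Delta$ in Theorem \ref{colour}, and in part (b) take $r=\Delta+(p-1)/2<p$.
The error term comes from the theorem of Baker, Harman and Pintz \cite{BHP} that
$[x-x^{0.525},x]$ contains a prime for all large $x$.
\end{proof}

In \cite{P} the congruence modulo 4 is obtained from a general theorem on the parity
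of the number of Eulerian transversals. That theorem also has a version for every
prime power, which is stronger than the original already for $q=2$.

\begin{theorem}\label{trans}
Let $q$ be a power of a prime $p$, and let $V=V_0\sqcup\dots\sqcup V_n$ be a finite
set. Let $w\colon V\times V\to\mathbb F_q$ satisfy $w(x,y)=-w(y,x)$ and vanish on each
$V_i\times V_i$. Assume that
$$
\sum_{x\in V_i}w(x,y_1)\cdots w(x,y_k)=0
$$
for all $i\ge1$, all $1\le k\le2q-3$ and all $y_1,\dots,y_k\in V$. Fix $x_0\in V_0$.
Then the number of choices of $x_1\in V_1,\dots,x_n\in V_n$ such that
$\sum_{j=0}^nw(x_i,x_j)=0$ for $i=0,\dots,n$ is congruent to $|V_1|\cdots|V_n|$
modulo $p$.
\end{theorem}

\begin{proof}
For $i\ge1$ adjoin to $V_i$ a point $o_i$, and let $w$ vanish on all pairs containing
it. Define a weight $\mu_i$ equal to 1 on $V_i$ and to $-|V_i|$ at $o_i$. The
$\mu_i$-weighted sum of $w(x,y_1)\cdots w(x,y_k)$ over $x$ then vanishes for all
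$0\le k\le2q-3$. Summation over $V_i$ is the same as $\mu_i$-weighted summation plus
$|V_i|$ times evaluation at $o_i$. So in $\mathbb F_q$ the required number equals
$$
\sum_{S\subset\{1,\dots,n\}}N_S\prod_{i\in\{1,\dots,n\}\setminus S}|V_i|.
$$
Here $N_S$ is the weighted number of choices of $(x_i)_{i\in S}$ for which the sums
$\sigma_i=\sum_{j\in S\cup\{0\}}w(x_i,x_j)$ vanish for all $i\in S\cup\{0\}$. Clearly
$N_\varnothing=1$. We show that $N_S=0$ for non-empty $S$.

The sums $\sigma_i$ add up to zero, so we may omit the equation $\sigma_l=0$ for one
$l\in S$. The indicator of the remaining system is
$$
(1-\sigma_0^{q-1})\prod_{i\in S\setminus\{l\}}(1-\sigma_i^{q-1}).
$$
Expand it into products of values of $w$. A factor coming from $\sigma_0$ involves
one of the variables $x_j$, $j\in S$, and any other factor involves at most two.
Thus these variables occur in each product at most $(q-1)(2|S|-1)<(2q-2)|S|$ times
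in total. One of them occurs in at most $2q-3$ factors, and the weighted sum over it
is zero.
\end{proof}

For example, the hypothesis holds if each $V_i$ is a copy of
$\mathbb F_q^2\setminus\{0\}$ and the skew-symmetric function $w$ is bilinear on each
$V_i\times V_j$. Taking $q=2$ and the adjacency function of a graph, we obtain the
next statement.

\begin{corollary}
Let the vertices of a graph be partitioned into independent sets of odd sizes, so
that every vertex has an even number of neighbours in every part. Then each vertex
belongs to an odd number of transversals that induce a subgraph with all degrees
even.
\end{corollary}

Summing over the vertices of one part, we see that the total number of such
transversals is odd. This is Theorem 1 of \cite{P}.

The best general bounds on $s\chi$ known to us before this work are Haxell's
$3\Delta-1$ \cite{H1} and $(11/4+o(1))\Delta$ \cite{H2}. Aharoni, Berger and Ziv
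\cite{ABZ} proved the fractional form of the conjecture. Axenovich and Martin
\cite{AM} proved the conjecture for $\Delta\ge|V|/6$, and Lo and Sanhueza-Matamala
\cite{LS} proved its asymptotic form when $\Delta$ is linear in $|V|$. It had not been
established for any fixed $\Delta\ge2$; see \cite{DMS}, and \cite{Hav} for a recent
account. For $\Delta=2$, McDonald and Puleo \cite{MP} treated graphs with at most
three triangles or at most one longer odd cycle, and Dalal, McDonald and Shan
\cite{DMS} reduced the problem to a conjecture on 3-colourings. We do not settle the
conjecture when $2\Delta+1$ is not a prime power. The first such value is $\Delta=7$,
where our bound is 15 instead of 14.

Several ingredients above have known sources. Applying the central coefficient to
this kind of problem is the idea of \cite{FS}, based on \cite{AT}. Identity
\eqref{switch} is the three-term Pl\"ucker relation. Congruence \eqref{key} is an
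elementary form of the fact that traces through the $q$-dimensional Steinberg module
of $SL_2$ are negligible, which underlies the Verlinde categories of \cite{BEO}. The
special role of size $p-1$ is familiar from Glynn's theorem on Latin squares \cite{G}
and from the coloured Tverberg theorem of \cite{BMZ}. Part (iii) is a standard
comparison of resolutions, modelled on the Euler class argument in topological
Tverberg theory. The proof of Theorem \ref{trans} extends the Chevalley--Warning
argument by which Ulyanov \cite{U} counted all solutions for $q=2$ and parts of size
three.

\end{document}
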